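\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bW}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sM}{\mathsf M}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{The dynamical exponent of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

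\begin{document}
\maketitle

\begin{abstract}
We study the heat-bath dynamics on the unit area $\gamma$-Liouville quantum gravity sphere in which regions of area at most $1/n$ are resampled given the rest of the surface. For $\gamma=\sqrt{8/3}$, a move cuts a Brownian disk out of the Brownian sphere and metrically glues in a new one.

For every $\gamma\in(0,2)$ we give explicit exponents $\theta_-\le\theta_+$ such that the surface is frozen at times $o(n^{\theta_-})$ and has changed macroscopically, with probability bounded below, by time $n^{\theta_+}$. The two exponents are always close: they are $0.5616$ and $0.5635$ in the spanning tree case $\gamma=\sqrt2$, and $0.4748$ and $0.4752$ in the Ising case $\gamma=\sqrt3$. For the Brownian sphere both equal $1/2$, and we obtain the time scale up to a constant factor. The proof that the surface moves uses the level two BPZ equation as a flow on the space of surfaces, and splits this flow into local moves.
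\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

For $\gamma\in(0,2)$, the \emph{$\gamma$-Liouville quantum gravity (LQG) sphere} \cite{DMS,DKRV} is the canonical random surface with the topology of the sphere coupled to matter of central charge $\mathbf c=25-6(2/\gamma+\gamma/2)^2$. When $\gamma=\sqrt{8/3}$, i.e.\ $\mathbf c=0$, it is equivalent to the Brownian sphere \cite{MS1,MS2,MS3}.

Gwynne and Miller \cite{GM-gluing} proved that conformally welding Brownian surfaces along their boundaries is the same as gluing them as metric spaces. They used this to identify the scaling limit of the self-avoiding walk on random quadrangulations \cite{GM-saw}. Ang, Holden and Sun \cite{AHS-loop} then showed that an SLE$_{8/3}$ loop cuts the Brownian sphere into two Brownian disks. Together these results give a surgery which preserves the law of the Brownian sphere: cut along a loop, discard one side, and glue in a new disk with the same perimeter and area.

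The goal of this paper is to determine how long it takes for small surgeries of this kind to change the surface on a macroscopic scale, and to study the same question for every $\gamma$. This is the continuum form of the problem of \emph{critical slowing down} for two-dimensional quantum gravity. Random surfaces are simulated by local moves such as edge flips, and the slowness of these moves is a long-standing obstacle; see, e.g., \cite{ABJBP}.

For uniform triangulations with $n$ vertices, Budzinski \cite{Bud} showed that at least order $n^{5/4}$ flips are needed to mix. For quadrangulations, Caraceni and Stauffer \cite{CS} placed the relaxation time between $n^{5/4}$ and $n^{11/2}$. The analogous problem for random trees has a sharp answer \cite{Ald,Sch,FT}, but there one can follow the subtree spanned by finitely many leaves. Dub\'edat and Shen \cite{DS} constructed a different dynamics for LQG, the stochastic Ricci flow, which changes the conformal factor and keeps the conformal structure. The dynamics below is observed through its effect on the conformal structure.

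We prove two-sided bounds for every $\gamma\in(0,2)$ which fix the dynamical exponent to within about $0.02$, and much more closely in the cases of most interest. For $\gamma=\sqrt{8/3}$ the bounds match up to constants.

Showing that the surface is frozen for a long time requires only good test functions, as in \cite{Bud}. The main difficulty is to show that it moves. The individual moves could largely cancel each other, and one has to rule this out on every scale between $1/n$ and $1$. We do so by a dual variational argument, in the spirit of Thomson's principle and of the $H_{-1}$ bounds of Kipnis and Varadhan \cite{KV}. Such an argument needs a flow on the state space whose divergence is under control. Our flow comes from the level two equation of Belavin, Polyakov and Zamolodchikov (BPZ) \cite{BPZ}, which was proved for Liouville theory by Kupiainen, Rhodes and Vargas \cite{KRV}. The boundary version of this equation is related to the quantum zipper \cite{Ang}. We also use that conformal restriction controls the variation of a loop measure under vector fields with a pole, an idea which appears in \cite{FW,DRC}. What is new here is the use of the bulk BPZ equation as a flow, and its exact decomposition into local moves.

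\subsection{Cutting and regluing the Brownian sphere}
\label{sec-brownian}

Let $\fw$ be Werner's measure on simple loops in the Riemann sphere \cite{Wer}, also called the SLE$_{8/3}$ loop measure. It is conformally invariant, so it is defined on any LQG sphere. Fix $n\geq3$ and consider the following dynamics on Brownian spheres of unit area.

\begin{quote}
Each loop which has a side of area at most $1/n$ rings at rate $\fw(d\eta)$. When a loop rings, this side is replaced by an independent Brownian disk with the same perimeter and area. The new disk is rotated uniformly and glued in according to boundary length.
\end{quote}

The precise definition is in Section~\ref{sec-dynamics}. We write $(S^n_t)_{t\ge0}$ for the stationary process. Moves of area between $1/(2n)$ and $1/n$ occur at mean rate of order $n$, so one unit of time corresponds to one sweep of a map with $n$ faces.

\begin{thm}
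\label{thm-brownian}
Let $(t_n)$ be any sequence of non-negative times. The Gromov--Hausdorff--Prokhorov distance between $S^n_0$ and $S^n_{t_n}$ tends to $0$ in probability if and only if $t_n/\sqrt n\to0$.
\end{thm}

Thus the surface starts to change after order $n^{3/2}$ moves of area about $1/n$. A region of area $1/n$ has diameter of order $n^{-1/4}$, so in terms of distances the dynamical exponent is $z=2$.

\subsection{Heat-bath dynamics for general $\gamma$}
\label{sec-results}

We identify an LQG surface with its area measure, which determines it \cite{BSS}. A \emph{surface} is then a probability measure $\mu$ on $\wh\C$, modulo M\"obius maps and complex conjugation.

For general $\gamma$ we let the same loops ring. When a loop rings, the surface is resampled from its conditional law given the part which lies on the large side of the loop. For $\gamma=\sqrt{8/3}$ this is the dynamics above. We again write $(S_t^n)_{t\ge0}$ for the stationary process, and we measure its motion with the following observables.

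\begin{defn}
\label{def-observable}
Let $k\ge4$. Let $\phi\not\equiv0$ be a smooth, real, symmetric function of $k$ distinct points of $\wh\C$. Assume that $\phi$ is invariant under M\"obius maps and conjugation, and has compact support modulo M\"obius maps. The associated \emph{cross-ratio observable} is
\[
\Phi(S)=\int\phi(z_1,\dots,z_k)\,\mu(dz_1)\cdots\mu(dz_k).
\]
\end{defn}

These observables are dense in $L^2$ (Lemma~\ref{lem-dense}). Put $b=\gamma^2/4$ and
\begin{equation}
\label{eq-theta}
\theta_-=\frac{\sqrt{1+6b+b^2}-1-b}{2b},\qquad
\theta_+=\frac{1+3b-\sqrt{1+2b+7b^2}}{2b}.
\end{equation}

\begin{thm}
\label{thm-main}
Let $\gamma\in(0,2)$ and let $\Phi$ be a cross-ratio observable. There are constants $c,C\in(0,\infty)$ such that for all $n\ge3$ and $t\ge0$,
\[
c\,\min\Big\{1,\frac{t}{n^{\theta_+}}\Big\}\;\le\;\E\Big[\big(\Phi(S^n_t)-\Phi(S^n_0)\big)^2\Big]\;\le\;C\,\frac{t}{n^{\theta_-}} .
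\]
\end{thm}

\begin{cor}
\label{cor-metric}
Let $\Theta$ be a measurable map from surfaces to a complete separable metric space $(X,d)$, and let $\Delta_n=d(\Theta(S_0^n),\Theta(S^n_{t_n}))$.
\begin{enumerate}
\item If $t_n=o(n^{\theta_-})$, then $\Delta_n\to0$ in probability.
\item If $\Theta(S)$ a.s.\ determines $S$ and $\Delta_n\to0$ in probability, then $t_n=o(n^{\theta_+})$.
\end{enumerate}
\end{cor}

Concavity of the square root gives $\sqrt{1+6b+b^2}+\sqrt{1+2b+7b^2}\le 2+4b$, with equality only for $b=2/3$. Hence $\theta_-\le\theta_+$, with equality exactly when $\gamma=\sqrt{8/3}$. One also checks that $2/5<\theta_\pm<1$. Numerically, the difference $\theta_+-\theta_-$ stays below $0.022$. Here are some values.
\[
\begin{array}{c|c|l|c|c}
\gamma&\mathbf c&\text{model}&\theta_-&\theta_+\\\hline
1&-25/2&\text{Schnyder woods}&0.7016&0.7161\\
\sqrt{4/3}&-7&\text{bipolar orientations}&0.6458&0.6548\\
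\sqrt2&-2&\text{spanning trees}&0.5616&0.5635\\
\sqrt{8/3}&0&\text{uniform maps}&1/2&1/2\\
\sqrt3&1/2&\text{Ising model}&0.4748&0.4752
\end{array}
\]

Our results have the following limits. For $\gamma\ne\sqrt{8/3}$ we bracket the exponent but do not determine it. We find the time at which macroscopic motion begins, and do not prove that $S_0^n$ and $S_t^n$ become independent at later times. Finally, our theorems concern the continuum dynamics, and we do not transfer them to edge flips.

\subsection{Basic notation}

We write $x\preceq y$ if $x\le Cy$ for a constant $C$ which does not depend on $n$ or on the locations and scales under consideration. We write $x\asymp y$ if $x\preceq y$ and $y\preceq x$. We put $|z|_+=\max\{1,|z|\}$, write $B(z,r)$ for a Euclidean ball, and write $m(g)=\int g\,dm$. The symbol $\partial$ denotes the Wirtinger derivative. We fix the balls
\[
U=B(-\tfrac12,\tfrac14),\qquad B_*=B(-\tfrac12,2e^{-10}).
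\]

\subsection{Outline}

Section~\ref{sec-prelim} recalls the quantum sphere and Werner's measure and defines the dynamics. Section~\ref{sec-area} proves two estimates for sums over scales, which produce $\theta_-$ and $\theta_+$. Section~\ref{sec-frozen} bounds the Dirichlet energy of cross-ratio observables. Section~\ref{sec-ibp} puts the BPZ equation in the form of an integration by parts formula. Section~\ref{sec-moves} localizes this formula and proves the main results. The appendix shows that loops are rarely thin.

The exponents can be guessed as follows. Resampling a region of Euclidean diameter $r$ changes cross-ratios by about $r^2$. So the Dirichlet energy is at most about $\sum r^4$, where the sum is over a tiling by cells of area $1/n$. This sum is of order $n^{-\theta_-}$.

In the other direction, consider the flow which deforms the conformal structure at rate $\sM=e^{-\gamma h/2}$. By the BPZ equation its divergence involves only two derivatives of the cutoff function. Restricting the flow to a cell $B$ therefore costs $r^{-2}\sM(B)$. The total cost $\sum r^{-4}\sM(B)^2$ is of order $n^{\theta_+}$.

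For a cell of area $1/n$ we have $\sM(B)\approx n^{1/2}r^{3+3b/2}$. The two sums are dual to each other precisely when $3+3b/2=4$, which is the case $\gamma=\sqrt{8/3}$.

\section{Preliminaries}
\label{sec-prelim}

\subsection{The quantum sphere}

Let $h$ be the whole-plane Gaussian free field with average zero on the unit circle. Its covariance is
\[
G(z,z')=\log\frac{|z|_+|z'|_+}{|z-z'|}.
\]
For $|a|<2$, let $M_a$ be the chaos measure $e^{ah}$, normalized so that its mean is Lebesgue measure. Define
\[
\wt\mu(dz)=|z|_+^{12b-4}\,|z(z-1)|^{-4b}\,M_\gamma(dz),\qquad A=\wt\mu(\C),\qquad\mu=\wt\mu/A,
\]
and let $\bP$ be the probability measure given by
\[
\bE[X]=Z^{-1}\E[A^pX],\qquad p=\frac1b-2,\qquad Z=\E[A^p].
\]
By \cite[Theorem 1.1]{AHS17}, the law of $\mu$ under $\bP$ is that of the unit area quantum sphere, embedded so that three independent samples from its area measure are at $0,1,\infty$. In particular, this law is invariant under the six M\"obius maps which permute these three points. We write $S$ for the unmarked surface.

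We use the standard moment bounds \cite{RV}, \cite[Lemma 3.10]{DKRV}: for a ball $B$ and $q\in\mathbb R$,
\begin{equation}
\label{eq-moments}
\E[M_a(B)^q]<\infty\quad\text{if }q<4/a^2,\qquad\qquad\E[A^q]<\infty\quad\text{if }q<1/b-1.
\end{equation}
The second bound remains true if $\wt\mu$ is multiplied by $e^{\gamma^2G(z,\cdot)}$, uniformly for $z$ in a compact subset of $\C\setminus\{0,1\}$. Small positive moments of $\wt\mu(B(0,\ep))$ decay as a power of $\ep$. By H\"older's inequality, for each $q>0$ there is then a $c>0$ such that
\begin{equation}
\label{eq-small-ball}
\bE[\mu(B(0,\ep))^q]\preceq\ep^c .
\end{equation}

Fix $|z|\le2$ and let $h_r(z)$ be the circle average. Under the unweighted law, $W_t=h_{e^{-t}}(z)-h_1(z)$ is a standard Brownian motion. The restriction $\wh h_t$ of $h(z+e^{-t}\cdot)-h_{e^{-t}}(z)$ to $\D$ has the law of $h|_\D$ and is independent of $W_t$. Let $\wh M_{a,t}$ be the mass $M_a(\D)$ computed from $\wh h_t$. Then
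\begin{equation}
\label{eq-scaling}
M_a(B(z,e^{-t}))\asymp\exp\Big(ah_1(z)+aW_t-\Big(2+\frac{a^2}2\Big)t\Big)\,\wh M_{a,t}.
\end{equation}

\subsection{Werner's measure}

We use two facts from \cite{Wer}.
\begin{enumerate}
\item If $f:V\to V'$ is a conformal map between domains, not necessarily simply connected, then $f$ takes the restriction of $\fw$ to loops in $V$ to the restriction of $\fw$ to loops in $V'$.
\item Up to a constant, $\fw$ is the image of $dx\,T^{-2}dT\,\mathbb P(d\xi)$ under the map which takes the outer boundary of $x+\sqrt T\xi$. Here $\xi$ is a planar Brownian loop of duration one.
\end{enumerate}

\subsection{Definition of the dynamics}
\label{sec-dynamics}

Let $\bW_n$ be the restriction of $\bP\otimes\fw$ to the event that one of the two components of $\wh\C\setminus\eta$ has $\mu$-mass at most $1/n$. We call this component $D$. The \emph{outside surface} $O$ is obtained by mapping the other component conformally to a disk and pushing $\mu$ forward. It is considered modulo conformal and anticonformal automorphisms of the disk.

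We will see in Proposition~\ref{prop-upper} that $\bW_n[\mu(D)^2]<\infty$. Since $\mu(D)$ is a function of $O$, the law of $O$ is $\sigma$-finite and we may condition on $O$. For $F=F(S)\in L^2(\bP)$, put
\begin{equation}
\label{eq-form}
\cE_n(F)=\int\operatorname{Var}\big(F(S)\mid O\big)\,d\bW_n=\inf_{F'}\int\big(F(S)-F'(O)\big)^2\,d\bW_n .
\end{equation}
Equivalently, $\cE_n(F)=\frac12\int(F(S)-F(S'))^2$, where $S$ and $S'$ are conditionally independent copies given $O$. This is the form of the jump process described in Section~\ref{sec-results}. Note that it decreases in $n$.

On the domain $\{\cE_n<\infty\}$ the form is Markovian, and it is closed by Fatou's lemma. It is densely defined by Lemma~\ref{lem-dense} and Proposition~\ref{prop-upper}. It therefore generates a symmetric conservative Markov semigroup $(P^n_t)$ \cite{FOT}, and this semigroup defines the joint law of $S^n_0$ and $S^n_t$. By the spectral theorem,
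\begin{equation}
\label{eq-spectral}
\E\big[(F(S^n_t)-F(S^n_0))^2\big]=2\,\bE[F(F-P_t^nF)]\le2t\,\cE_n(F),\qquad\cE_n(P^n_tF)\le t^{-1}\bE[F^2].
\end{equation}

Suppose that $\gamma=\sqrt{8/3}$. By \cite[Theorem 1.1]{AHS-loop}, the two sides of $\eta$ are quantum disks of equal perimeter which are welded with a uniform rotation, and before conditioning on the total area they are independent given the perimeter. Quantum disks are Brownian disks \cite{MS2}, and the welding is a metric gluing \cite{GM-gluing,AHS-loop}. So we recover the dynamics of Section~\ref{sec-brownian}. The proofs below use only \eqref{eq-form}.

\begin{lem}
\label{lem-dense}
Cross-ratio observables are dense in the space of square integrable functions of $S$.
\end{lem}
\begin{proof}
Sample $z_1,z_2,\dots$ independently from $\mu$. By the law of large numbers, this sequence modulo M\"obius maps and conjugation determines $S$. By martingale convergence, $F(S)$ is an $L^2$ limit of invariant functions $\phi(z_1,\dots,z_k)$. We may take these to be smooth with compact support modulo M\"obius maps. Now take conditional expectations given $S$, and note that symmetrizing $\phi$ does not change the result.
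\end{proof}

\section{Sums over scales}
\label{sec-area}

Both exponents come from a Girsanov transform of the circle average process. Some care is needed because the total area $A$ enters the cutoff and has only finitely many moments. Estimating each scale separately would lose a factor of $\log n$. The next lemma avoids this loss by summing over scales before applying H\"older's inequality.

Throughout this section $|z|\le2$, $t$ ranges over the non-negative integers, and $B_t=B(z,e^{-t})$. We put $\varpi(y)=\min\{y,1/y\}^\delta$ for a small $\delta>0$. Note that $\varpi(xy)\le\varpi(x)/\varpi(y)$.

\begin{lem}
\label{lem-sum}
Let $(R,q_R)$ be either $(A,1/b-1)$ or $(M_\gamma(B_*),1/b)$. Let $a<0$ and $\lambda,c\in\mathbb R$. Let $Y_t=Y(\wh h_t)\ge0$, where $\E[Y^q]<\infty$ for some $q>1$ with $1/q+\max\{\lambda,0\}/q_R<1$. If $\delta$ is small enough, then uniformly in $N>0$ and $z$,
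\[
\sum_t\E\Big[e^{aW_t-a^2t/2+ch_1(z)}\,R^\lambda\,Y_t\;\varpi\big(NM_\gamma(B_t)/R\big)\Big]\preceq1 .
\]
\end{lem}
\begin{proof}
\emph{Step 1: change of measure.} Weighting by $e^{aW_t-a^2t/2}$ shifts $h$ by the function
\[
y\mapsto a\log\frac{\max\{|y-z|,1\}}{\max\{|y-z|,e^{-t}\}}
\]
plus a bounded constant. This adds $at$ to $W_t$, changes $h_1(z)$ by a bounded amount, and does not change $\wh h_t$.

Since $a<0$, the shift is bounded above. It is bounded below away from $z$. Fix two disks in $B_*$ with disjoint closures, and let $R_-$ be the smaller of their $M_\gamma$-masses. The shifted value $R_t$ of $R$ then satisfies $R_-\preceq R_t\preceq R$.

By \eqref{eq-scaling}, the sum in the statement is at most a constant times $\E[\Xi\,\mathcal N(\log(R/N))]$, where
\[
\mathcal N(x)=\sum_tY_t'\,e^{-\delta|X_t-x|},\qquad X_t=\gamma W_t+(\gamma a-2-2b)t,\qquad Y'_t=Y_t/\varpi(\wh M_{\gamma,t}),
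\]
and $\Xi=e^{C|h_1(z)|}(R^\lambda+R_-^\lambda)(R/R_-)^\delta$.

\emph{Step 2: H\"older's inequality.} Choose $1<q_1<q_2<q$ with $1/q_1+\max\{\lambda,0\}/q_R<1$. By \eqref{eq-moments}, for small $\delta$ we have $Y'_t\in L^{q_2}$ and $\Xi\in L^{q_3}$ for some $q_3$ with $1/q_1+1/q_3<1$.

Let $\mathcal N_0(x)=\sum_te^{-\delta|X_t-x|}$. Since $X$ is a Gaussian random walk with negative drift, the number of its visits to a unit interval has an exponential tail, uniformly in the interval. So all moments of $\mathcal N_0(x)$ are bounded uniformly in $x$. Moreover,
\[
\mathcal N(x)\le\Big(\sum_t(Y'_t)^{q_2}e^{-\delta|X_t-x|}\Big)^{1/q_2}\mathcal N_0(x)^{1-1/q_2}.
\]
The first factor is bounded in $L^{q_2}$, because $Y_t'$ is independent of $X_t$. Hence $\sup_x\|\mathcal N(x)\|_{q_1}\preceq1$.

Finally, $\mathcal N(x)\asymp\mathcal N(x')$ for $|x-x'|\le1$. Splitting according to the integer part of $\log R$ gives
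\[
\E[\Xi\,\mathcal N(\log(R/N))]\preceq\sum_{j\in\mathbb Z}\mathbb P\big[j\le\log R<j+1\big]^{1-1/q_1-1/q_3}.
\]
This is finite by \eqref{eq-moments}.
\end{proof}

\begin{lem}
\label{lem-thin}
Uniformly in $N>0$ and $|z|\le 2$,
\[
\sum_te^{-2t}\,\bP\big[NM_\gamma(B_t)\le A\big]\preceq N^{-\theta_-}.
\]
\end{lem}
\begin{proof}
Write $\theta=\theta_-$ and $y=NM_\gamma(B_t)/A$. For $\delta\le\theta$ we have $\one_{\{y\le1\}}\le y^{-\theta}\varpi(y)$. Put $a=-\gamma\theta$. The exponent $\theta$ solves $b\theta^2+(1+b)\theta=1$, so \eqref{eq-scaling} gives
\[
e^{-2t}A^py^{-\theta}\asymp N^{-\theta}\,e^{aW_t-a^2t/2+ah_1(z)}\,A^{p+\theta}\,\wh M_{\gamma,t}^{-\theta}.
\]
Apply Lemma~\ref{lem-sum} with $R=A$. This is allowed because $p+\theta<1/b-1$ and $\wh M_{\gamma,t}^{-\theta}$ has all moments.
\end{proof}

The second estimate concerns the random measure
\begin{equation}
\label{eq-M}
\sM=A^{1/2}M_{-\gamma/2}|_U .
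\end{equation}

\begin{lem}
\label{lem-cost}
Fix $\delta_0>0$ and put $y_t=n\mu(B_t)$. Uniformly in $n$ and in $z\in B(-\frac12,\frac18)$,
\[
\sum_{t\ge6}e^{6t}\,\bE\Big[\sM(B_t)^2\,y_t^{1/5}\,;\;y_t\ge\tfrac12,\ \mu(B_*)\ge\delta_0\Big]\preceq n^{\theta_+}.
\]
\end{lem}
\begin{proof}
Write $\theta=\theta_+$ and $R=M_\gamma(B_*)$. On the event $\{\mu(B_*)\ge\delta_0\}$ we have $A\asymp R$ and $y_t\asymp y:=nM_\gamma(B_t)/R$. For $\delta\le\theta-1/5$ we have $y_t^{1/5}\one_{\{y_t\ge1/2\}}\preceq y^\theta\varpi(y)$ on this event.

Put $a=-\gamma(1-\theta)$. The exponent $\theta$ solves $2-b-(2+2b)\theta=-2b(1-\theta)^2$, so \eqref{eq-scaling} gives
\[
e^{6t}R^{p+1}M_{-\gamma/2}(B_t)^2y^\theta\asymp n^\theta\,e^{aW_t-a^2t/2+ah_1(z)}\,R^\lambda\,Y_t,
\]
where $\lambda=1/b-1-\theta$ and $Y_t=\wh M_{-\gamma/2,t}^2\wh M_{\gamma,t}^\theta$.

By \eqref{eq-moments}, $Y_t\in L^q$ whenever $1/q>b/2+b\theta$. To apply Lemma~\ref{lem-sum} we therefore need $b/2+b\theta+b\max\{\lambda,0\}<1$. If $\lambda>0$, the left side equals $1-b/2$. If $\lambda\le0$, it suffices to note that $b\theta<1/2$, which holds because $1+2b+7b^2>9b^2$.
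\end{proof}

\section{The surface is frozen before time $n^{\theta_-}$}
\label{sec-frozen}

\begin{prop}
\label{prop-upper}
We have $\bW_n[\mu(D)^2]\preceq n^{-\theta_-}$. For each cross-ratio observable $\Phi$, we have $\cE_n(\Phi)\preceq n^{-\theta_-}$.
\end{prop}

The idea is to compare $\Phi(S)$ with the same observable evaluated on the outside surface, after filling the hole with a round disk. The difference is controlled by the following quantity. In the embedding with marked points $0,1,\infty$, let $\ep$ be the spherical diameter of $D$, let $d$ be the spherical distance from $D$ to $\{0,1,\infty\}$, and put
\[
\sigma=\frac{\ep^2}{\max\{\ep,d\}} .
\]

\begin{lem}
\label{lem-loops}
We have $\bW_n[\sigma^2\,;\,0,1,\infty\notin D]\preceq n^{-\theta_-}$ and $\bW_n[\mu(D)^2]\preceq n^{-\theta_-}$.
\end{lem}
\begin{proof}
Write $\theta=\theta_-$ and fix a small constant $c>0$.

\emph{Step 1: large loops.} By Lemma~\ref{lem-thin} and the symmetry $z\mapsto1/z$, a given spherical ball of radius $\rho$ has $\mu$-mass at most $1/n$ with probability $\preceq\rho^{-2}n^{-\theta}$. We apply this to a largest ball contained in a side of $\eta$, and sum over dyadic $\rho$ using Lemma~\ref{lem-macro}. This gives
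\begin{equation}
\label{eq-large}
\bW_n[\text{both sides of $\eta$ have spherical diameter at least }c]\preceq n^{-\theta}.
\end{equation}
It remains to treat $\ep<c$ in the first assertion.

\emph{Step 2: small loops.} The six M\"obius maps which permute $0,1,\infty$ are bi-Lipschitz on the sphere. So we may assume that $D$ meets $\{|z|\le1,\ \operatorname{Re}z\le1/2\}$, and hence that $D\subset B(0,2)$.

Write $\eta$ as the outer boundary of $x+\sqrt T\xi$ and let $\Lambda$ be as in Lemma~\ref{lem-hull}. With $r=\sqrt T/\Lambda$, there is a point $z$ such that $B(z,r)\subset D\subset B(z,\Lambda^2r)$. Thus $\sigma^2\preceq\Lambda^8r^4/\max\{r,|z|\}^2$. For fixed $\xi$ we change variables from $(x,T)$ to $(z,r)$, and then integrate over $\xi$. The contribution of these loops is at most a constant times
\[
\int_{|z|\le2}dz\int_0^1\frac{r\,dr}{\max\{r,|z|\}^2}\;\bP[\mu(B(z,r))\le1/n].
\]
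Consider the part of the integral where $\max\{r,|z|\}\in(\rho/2,\rho]$, for a dyadic $\rho\le2$. There $\wt\mu(B(z,r))\succeq\rho^{-4b}M_\gamma(B(z,r))$. By Lemma~\ref{lem-thin} with $N\asymp n\rho^{-4b}$, this part is $\preceq n^{-\theta}\rho^{4b\theta}$. Summing over $\rho$ proves the first assertion.

\emph{Step 3: the area of $D$.} The marked points are independent samples from $\mu$, and $\mu(D)\le1/3$. Hence
\[
\bW_n[\mu(D)^2]\preceq\bW_n\big[\mu(D)\,;\,0\in D,\ 1,\infty\notin D\big].
\]
Loops with $\ep\ge c$ are handled by \eqref{eq-large}. For $\ep<c$ we have $\mu(D)\le n^{-\theta}\mu(B(0,2\ep))^{1-\theta}$. By scale invariance, the $\fw$-mass of the loops which surround $0$ and have diameter in a given dyadic interval is a finite constant. So \eqref{eq-small-ball} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
Let $\psi$ be a conformal map from $\wh\C\setminus\overline D$ onto a round disk. Put
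\[
F'(O)=\int_{(\wh\C\setminus\overline D)^k}\phi(\psi(z_1),\dots,\psi(z_k))\,d\mu^{\otimes k}.
\]
This does not depend on the choice of $\psi$, and it is a function of $O$. By Jensen's inequality,
\begin{equation}
\label{eq-jensen}
(\Phi(S)-F'(O))^2\preceq\mu(D)^2+\int_{(\wh\C\setminus\overline D)^k}|\phi(\mathbf z)-\phi(\psi(\mathbf z))|^2\,d\mu^{\otimes k}.
\end{equation}
Let $\sigma_{ijl}$ be the quantity $\sigma$ in the embedding which sends $(z_i,z_j,z_l)$ to $(0,1,\infty)$. We claim that
\begin{equation}
\label{eq-schiffer}
|\phi(\mathbf z)-\phi(\psi(\mathbf z))|\preceq\sum_{i,j,l\text{ distinct}}\sigma_{ijl}.
\end{equation}

Work in the embedding with $(z_1,z_2,z_3)=(0,1,\infty)$. We may assume that $\ep$ is small, since otherwise $\sigma_{123}\succeq1$. In a rotated coordinate in which $0\in D$, choose $\psi$ so that $\psi(z)=z+O(1/z)$ at infinity. By the area theorem, $\psi$ moves each point $z$ by a spherical distance $\preceq\ep^2/\max\{\ep,\operatorname{dist}(z,D)\}\le\ep$.

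If $\phi(\mathbf z)$ or $\phi(\psi(\mathbf z))$ is non-zero, it follows that the points of both configurations are separated by a constant depending only on $\phi$. The function $\phi$ is Lipschitz on such configurations, and the embeddings defined by the various triples are uniformly bi-Lipschitz to each other. This proves \eqref{eq-schiffer}.

Now integrate \eqref{eq-jensen} against $\bW_n$. Each triple $(z_i,z_j,z_l)$ can be taken as the three marked points, so the result follows from \eqref{eq-form} and Lemma~\ref{lem-loops}.
\end{proof}

\section{Integration by parts}
\label{sec-ibp}

For $w\in U$ put
\[
\kappa_w(z)=\frac1{z-w},\qquad u_w(z)=\frac{z(z-1)}{w(w-1)(z-w)},\qquad\tau(w)=\frac{2w-1}{w(w-1)}.
\]
The vector field $u_w$ has a simple pole at $w$ and fixes $0,1,\infty$.

A \emph{cylinder function} is a function $F(\mu)=\Psi(\mu(g_1),\dots,\mu(g_l))$, where $\Psi$ is smooth and the $g_i$ are smooth real functions on $\wh\C$. Its derivative along $u_w$ is
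\[
\cL_wF=\sum_i\partial_i\Psi\cdot\mu(u_w\partial g_i).
\]
A \emph{test function} $H(w,\mu)$ is a cylinder function for which $\Psi$ and the $g_i$ also depend smoothly on $w$, and which has compact support in $w\in U$. We define
\[
\cD H=\frac1b\,\partial_w^2H-\partial_w(\tau H)-\frac{2-3b}{4w(w-1)}H+\cL_wH,\qquad K_H=\int\cD H(w,\mu)\,\sM(dw).
\]

\begin{prop}
\label{prop-ibp}
We have
\begin{equation}
\label{eq-integrable}
\bE\Big[\int\big(1+\mu(|\kappa_w|^2)\big)\,\sM(dw)\Big]<\infty .
\end{equation}
For each test function $H$, and each cylinder function or cross-ratio observable $F$,
\begin{equation}
\label{eq-ibp}
\bE[F\,K_H]=-\bE\Big[\int H(w,\mu)\,\cL_wF\;\sM(dw)\Big].
\end{equation}
\end{prop}

For a cross-ratio observable, $\cL_w\Phi$ means $\int\sum_iu_w(z_i)\partial_{z_i}\phi\,d\mu^{\otimes k}$. Formula \eqref{eq-ibp} is a form of the BPZ equation. We need it for general functions of the area measure, so we include a proof. Like the proof in \cite{KRV}, it is based on Gaussian integration by parts.

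\begin{proof}
Put $s=p+\frac12=\frac1b-\frac32$ and
\[
m_w=\rho_wM_\gamma,\qquad\rho_w(z)=|z-w|^{2b}\,|z|_+^{10b-4}\,|z(z-1)|^{-4b}.
\]
By \eqref{eq-M} and Girsanov's theorem,
\begin{equation}
\label{eq-palm}
\bE\Big[\int X(w,\mu)\,\sM(dw)\Big]=Z^{-1}\int_U\E\Big[m_w(\C)^s\,X\Big(w,\frac{m_w}{m_w(\C)}\Big)\Big]\,dw .
\end{equation}
Since $s<1/b-1$, the expectation $\E[m_w(\C)^s]$ is bounded. A second application of Girsanov's theorem, together with the remark after \eqref{eq-moments}, shows that
\begin{equation}
\label{eq-near-w}
\E\big[m_w(\C)^{s-1}m_w(|\kappa_w|^2\one_{B(w,r)})\big]\preceq\int_{B(w,r)}|z-w|^{2b-2}dz\preceq r^{2b}\qquad(r\le1/8).
\end{equation}
This proves \eqref{eq-integrable}.

Fix $w$ and write $m=m_w$ and $\kappa=\kappa_w$. Given a cylinder function $F$, write
\[
m(\C)^sF\big(m/m(\C)\big)=\Psi(m(g_0),\dots,m(g_l)),\qquad g_0\equiv1,
\]
where $\Psi$ is now homogeneous of degree $s$. Its partial derivatives satisfy $|\Psi_i|\preceq m(\C)^{s-1}$ and $|\Psi_{ij}|\preceq m(\C)^{s-2}$. Repeated indices are summed below.

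\medskip
\emph{Step 1: smooth vector fields.} Let $u\in C_c^\infty(\C\setminus\{0,1,w\})$ and put
\[
\wh u(z,z')=\frac{u(z)-u(z')}{z-z'},\qquad J(z)=b\kappa(z)-\frac{2b}z-\frac{2b}{z-1}.
\]
We claim that
\begin{equation}
\label{eq-transport}
\E\Big[\Psi_i\,m\big(\partial(ug_i)+uJg_i\big)-b\,\Psi_{ij}\iint\wh u(z,z')\,g_i(z)g_j(z')\,m(dz)\,m(dz')\Big]=0 .
\end{equation}

First restrict $m$ to a large compact subset of $\C\setminus\{0,1\}$, and convolve $h$ with a radial mollifier at scale $\delta$. Let $G_\delta$ be the resulting covariance. Girsanov's theorem gives
\[
\E[\Psi_i\,m(\partial(ug_i))]=\int\partial(ug_i)(z)\,\rho_w(z)\,\E\big[\Psi_i(e^{\gamma^2G_\delta(z,\cdot)}m)\big]\,dz .
\]
We integrate by parts in $z$ and then undo the change of measure. The result is
\[
\E\Big[\Psi_i\,m\big(\partial(ug_i)+ug_i\,\partial\log\rho_w\big)+4b\,\Psi_{ij}\iint u(z)g_i(z)g_j(z')\,\partial_zG_\delta(z,z')\,m(dz)\,m(dz')\Big]=0 .
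\]

With $\ell=\partial\log|\cdot|_+$, we have $\partial\log\rho_w=J+(10b-4)\ell$. Also $\partial_zG_\delta(z,z')=-\frac12\kappa^\delta(z-z')+\ell^\delta(z)$, where $\kappa^\delta$ and $\ell^\delta$ are mollifications of $1/z$ and $\ell$. By homogeneity $\Psi_{ij}m(g_j)=(s-1)\Psi_i$, and $4b(s-1)=4-10b$. So the terms involving $\ell$ cancel as $\delta\to0$.

Since $\kappa^\delta$ is odd, we may symmetrize the remaining double integral. Its kernel becomes $-b(u(z)-u(z'))\kappa^\delta(z-z')$, which is uniformly bounded and equals $-b\wh u$ outside a shrinking neighborhood of the diagonal. All terms are now bounded by a constant times $m(\C)^s$, which is uniformly integrable, and the limiting measure has no atoms. Letting $\delta\to0$ and then exhausting $\C\setminus\{0,1\}$ proves \eqref{eq-transport}.

\medskip
\emph{Step 2: the vector field $u_w$.} Multiply $u_w$ by standard cutoffs near $0,1,w,\infty$. Uniformly in the cutoffs, $|\partial(ug_i)|+|uJ|\preceq1+|\kappa|^2$ and $|\wh u(z,z')|\preceq1+|\kappa(z)|^2+|\kappa(z')|^2$. By \eqref{eq-near-w} and dominated convergence, \eqref{eq-transport} holds for $u=u_w$.

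Put $c_0=1/(w(w-1))$. Then $u_w=\kappa+\tau+c_0(z-w)$, so
\[
\wh u_w(z,z')=c_0-\kappa(z)\kappa(z'),\qquad\partial u_w+u_wJ=(b-1)\kappa^2-b\tau\kappa+(1-3b)c_0 .
\]
Define
\[
Y=\E[\Psi],\qquad Y_1=-b\,\E[\Psi_i\,m(\kappa g_i)],\qquad Y_2=\E\big[b^2\Psi_{ij}\,m(\kappa g_i)\,m(\kappa g_j)+b(b-1)\Psi_i\,m(\kappa^2g_i)\big].
\]
By homogeneity, the terms containing $c_0$ add up to $c_0s(1-3b-b(s-1))Y=-\frac14(2-3b)c_0Y$. Hence \eqref{eq-transport} reads
\begin{equation}
\label{eq-bpz}
\frac1bY_2+\tau Y_1-\frac{2-3b}{4w(w-1)}Y+\E\big[\Psi_i\,m(u_w\partial g_i)\big]=0 .
\end{equation}

\medskip
\emph{Step 3: integrating in $w$.} We have $\partial_w\rho_w=-b\kappa\rho_w$ and $\partial_w^2\rho_w=b(b-1)\kappa^2\rho_w$. So $Y_1$ and $Y_2$ are the first two derivatives of $Y$ with respect to the point $w$ in $m_w$. To justify this, replace $|z-w|^{2b}$ by $(|z-w|^2+\delta)^b$ and let $\delta\to0$; the bound \eqref{eq-near-w} holds for the regularized terms uniformly in $\delta$.

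Apply \eqref{eq-bpz} with $F=H(w,\cdot)$ and integrate over $w$. With the same regularization, integration by parts moves the derivatives from $m_w$ onto $H$. By \eqref{eq-palm} we obtain $\bE[K_H]=0$. Since $\cD(HF)=F\cD H+H\cL_wF$, this proves \eqref{eq-ibp} for cylinder functions.

By $C^1$ approximation, \eqref{eq-ibp} extends to $F=\int\phi\,d\mu^{\otimes k}$ with $\phi\in C_c^\infty(\C^k)$. For a cross-ratio observable, cut $\phi$ off where some $|z_i-z_j|$ is small or some $|z_i|$ is large. The derivative of a logarithmic cross-ratio along $u_w$ is a sum of four values of $\pm\wh u_w$. So the derivatives along $u_w$ of $\phi$ and of the cutoffs are $\preceq1+\sum_i|\kappa_w(z_i)|^2$, and \eqref{eq-integrable} allows us to remove the cutoffs.
\end{proof}

We call a test function \emph{admissible} if it has the form $H=f(w)F_0(\mu)$, where
\begin{itemize}
\item $f$ is supported in $B(-\frac12,e^{-10})$;
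\item the functions $g_i$ which define $F_0$ are constant on a neighborhood of the support of $f$;
\item for some $\delta_0>0$, the function $F_0$ and its derivatives vanish on $\{\mu(B_*)<\delta_0\}$.
\end{itemize}
In this case $\cD H$ is bounded, so $K_H\in L^1(\bP)$. The next lemma says that admissible test functions detect every cross-ratio observable.

\begin{lem}
\label{lem-nonzero}
For each cross-ratio observable $\Phi$ there is an admissible $H$ with $\bE[\Phi K_H]\ne0$.
\end{lem}
\begin{proof}
Suppose not. By \eqref{eq-ibp} and \eqref{eq-palm}, for a.e.\ $w\in B(-\frac12,e^{-10})$ we have
\[
\E\big[m_w(\C)^s\,(F_0\,\cL_w\Phi)(m_w/m_w(\C))\big]=0
\]
for all $F_0$ in any given countable family of cylinder functions which are admissible near $w$. We can choose this family to be closed under products, to contain a sequence increasing to $1$, and to generate the Borel $\sigma$-algebra of measures with no atom at $w$. Hence for a.e.\ such $w$, almost surely
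\[
\int R_w\,dm_w^{\otimes k}=0,\qquad\text{where }R_w=\sum_iu_w(z_i)\partial_{z_i}\phi .
\]

By the Cameron--Martin theorem, the same holds with $e^gm_w$ in place of $m_w$, simultaneously for countably many $g\in C_c^\infty(\C)$. By dominated convergence, it then holds for $qm_w$ for every bounded measurable $q\ge0$. Since $R_w$ is symmetric, polarization shows that $R_w=0$ a.e.\ for $m_w^{\otimes k}$. As $m_w$ has full support, $R_w\equiv0$.

On the other hand, choose distinct points $z_1,\dots,z_k\in\C\setminus\{0,1\}$ at which $\partial_{z_1}\phi\ne0$. Then $w\mapsto R_w(\mathbf z)$ is a rational function with a pole at $z_1$, so it has only finitely many zeros. This is a contradiction.
\end{proof}

\section{The surface moves by time $n^{\theta_+}$}
\label{sec-moves}

The main result of this section is the following inequality. It applies to every bounded function, with no regularity assumption, and this is what rules out cancellations between moves.

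\begin{prop}
\label{prop-flow}
Let $H$ be admissible. There is a constant $C$ such that for all $n\ge3$ and all bounded measurable functions $F$ of the surface,
\[
\big|\bE[F\,K_H]\big|^2\le C\,n^{\theta_+}\,\cE_n(F).
\]
\end{prop}

We first show that if a test function is supported in a small ball, then it detects only the extent to which $F$ depends on the inside of a surrounding loop. We then write $H$ as a sum of test functions supported in balls of area about $1/n$.

\subsection{Localization inside a loop}

For a ball $B(x,r)$, let $\fA(x,r)$ be the set of loops which surround $x$ and lie in $\{3r\le|z-x|\le7r\}$. Its $\fw$-mass is a finite constant.

\begin{lem}
\label{lem-local}
Suppose that $B(x,8r)\subset U$. Let $H$ be a test function supported in $w\in B(x,r)$. Let $X\in L^1(\bP)$ be a non-negative random variable which vanishes unless $\mu(B(x,7r))\le1/n$, and assume that
\[
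r^2|K_H|+\int|H|\,d\sM\le X .
\]
Let $F$ be a bounded function of the surface and let $\overline F(O)$ be its conditional mean given $O$ under $\bW_n$. Then
\[
\big|\bE[FK_H]\big|\preceq r^{-2}\,\bE\Big[X\int_{\fA(x,r)}|F(S)-\overline F(O)|\,\fw(d\eta)\Big].
\]
\end{lem}
\begin{proof}
Write $\fA=\fA(x,r)$. For $\eta\in\fA$, let $\psi_\eta$ be the conformal map from the unbounded side of $\eta$ onto $\wh\C\setminus\overline\D$ with $\psi_\eta(\infty)=\infty$ and $\psi_\eta(0)>0$. Consider functions of the form
\begin{equation}
\label{eq-outside}
F'(\mu,\eta)=\Psi\big(\mu(g_1\circ\psi_\eta),\dots,\mu(g_l\circ\psi_\eta)\big),
\end{equation}
where each $g_i$ is smooth with compact support in $\wh\C\setminus\overline\D$, and $g_i\circ\psi_\eta$ is extended by zero. For each $\eta$ this is a cylinder function, with bounds which are uniform over $\fA$.

\emph{Step 1: averaging over the loop.} Let $\chi\ge0$ be a Lipschitz function supported in $[4,6]$ and positive on $(4,6)$. For loops surrounding $x$ put
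\[
\omega(\eta)=c\,\chi\Big(\min_{z\in\eta}\frac{|z-x|}r\Big)\,\chi\Big(\max_{z\in\eta}\frac{|z-x|}r\Big),
\]
and put $\omega=0$ for other loops. We choose $c$, which does not depend on $x$ or $r$, so that $\int\omega\,d\fw=1$. Define $F''(\mu)=\int F'(\mu,\eta)\,\omega(\eta)\,\fw(d\eta)$.

Fix $w\in B(x,r)$. For small $v\in\C$, the map $f_v(z)=z+vu_w(z)$ is conformal outside $B(x,2r)$ and fixes $0$ and $\infty$. Hence $\psi_{f_v(\eta)}\circ f_v=\psi_\eta$. Let $\mu_v$ be the pushforward under $f_v$ of the restriction of $\mu$ to the complement of $B(x,2r)$. Then $F'(\mu_v,f_v(\eta))=F'(\mu,\eta)$. By the conformal invariance of $\fw$,
\[
F''(\mu_v)=\int_\fA F'(\mu,\eta)\,\omega(f_v(\eta))\,\fw(d\eta),\qquad\int_\fA\omega(f_v(\eta))\,\fw(d\eta)=1 .
\]
So for any number $y$,
\[
F''(\mu_v)-F''(\mu)=\int_\fA\big(F'(\mu,\eta)-y\big)\big(\omega(f_v(\eta))-\omega(\eta)\big)\,\fw(d\eta).
\]
The map $f_v$ moves points of $\eta$ by $\preceq|v|/r$, so $|\omega(f_v(\eta))-\omega(\eta)|\preceq|v|/r^2$. Moreover $\cL_wF''=\partial_vF''(\mu_v)|_{v=0}$. Taking $y=F(S)$, we obtain
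\begin{equation}
\label{eq-local}
r^2|\cL_wF''|+|F(S)-F''(\mu)|\preceq\int_\fA|F(S)-F'(\mu,\eta)|\,\fw(d\eta).
\end{equation}
The bound for the second term uses only that $\omega$ is bounded and has integral one.

\emph{Step 2: conclusion.} Apply \eqref{eq-ibp} to $F'(\cdot,\eta)$ and integrate against $\omega\,d\fw$. This gives
\[
\bE[FK_H]=\bE[(F-F'')K_H]-\bE\Big[\int H\,\cL_wF''\,d\sM\Big].
\]
By \eqref{eq-local}, the assertion of the lemma holds with $F'$ in place of $\overline F(O)$.

On the event $\{X>0\}$, the small side of each $\eta\in\fA$ is its bounded side. So $\overline F(O)$ is a bounded measurable function of the pushforward of $\mu$ under $\psi_\eta$. Such a function can be approximated by functions of the form \eqref{eq-outside} in $L^1$ of the finite measure $X\,d\bP\,d\fw|_\fA$. The lemma follows.
\end{proof}

\subsection{Decomposition into cells of area $1/n$}

\begin{proof}[Proof of Proposition~\ref{prop-flow}]
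Since $\cE_n$ decreases in $n$, we may assume that $n>1/\delta_0$, where $\delta_0$ is the constant in the definition of admissibility.

\emph{Step 1: a partition of unity.} Let $g$ be the twentieth power of a smooth, radially non-increasing function which equals $1$ on $B(0,10)$ and vanishes outside $B(0,20)$. Then
\begin{equation}
\label{eq-g}
|\nabla g|\preceq g^{19/20},\qquad|\nabla^2g|\preceq g^{9/10}.
\end{equation}
Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $j\ge10$ put $r_j=e^{-j}$ and
\[
g_{j,w}(z)=g\Big(\frac{z-w}{r_j}\Big),\qquad V_j(w,\mu)=\chi\big(n\mu(g_{j,w})\big).
\]
Then $V_j$ increases in $j$. Since $\mu$ has no atoms, $V_j=1$ for all $w$ once $j$ is large enough. Also $HV_{10}=0$, because $g_{10,w}=1$ on $B_*$ for $w$ in the support of $H$.

Let $(\zeta_{j,x})_{x\in r_j\mathbb Z^2}$ be a smooth partition of unity, with $\zeta_{j,x}$ supported in $B(x,r_j)$ and derivatives of the natural size. For $I=(j,x)$ with $j\ge11$, put
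\[
H_I=H\,\zeta_{j,x}\,(V_j-V_{j-1}).
\]
Then $H=\sum_IH_I$ and $K_H=\sum_IK_{H_I}$. We keep only those $I$ for which $B(x,r_j)$ meets the support of $f$.

\emph{Step 2: the size of each piece.} Write $r=r_j$ and $y(w)=n\mu(B(w,55r))$. The function $V_j-V_{j-1}$ and its derivatives vanish unless
\[
n\mu(g_{j,w})\le1\qquad\text{and}\qquad n\mu(g_{j-1,w})\ge\tfrac12 .
\]
For $w\in B(x,r)$, these conditions imply that $\mu(B(x,7r))\le1/n$ and $y(w)\ge\frac12$.

Let $i\in\{j-1,j\}$. The derivatives of $V_i$ vanish unless $n\mu(g_{i,w})\le1$. In that case, \eqref{eq-g} and H\"older's inequality give
\[
n\mu(|\nabla g_{i,w}|)\preceq r^{-1}y(w)^{1/20},\qquad n\mu(|\nabla^2g_{i,w}|)\preceq r^{-2}y(w)^{1/10}.
\]
On the support of $\nabla g_{i,w}$ we have $|u_w|\preceq r^{-1}$. The function $H$, its derivatives in $w$, and $\cL_wH$ are bounded. Therefore
\begin{equation}
\label{eq-piece}
r^2|\cD H_I|+|H_I|\preceq y(w)^{1/10}\,\one\big\{w\in B(x,r),\ y(w)\ge\tfrac12,\ \mu(B(x,7r))\le\tfrac1n,\ \mu(B_*)\ge\delta_0\big\}.
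\end{equation}
In particular $\sum_I|K_{H_I}|\preceq n\int\mu(|\kappa_w|^2)\,\sM(dw)$, which is integrable by \eqref{eq-integrable}. So $\bE[FK_H]=\sum_I\bE[FK_{H_I}]$.

\emph{Step 3: summation.} Let $X_I$ be the integral of the right side of \eqref{eq-piece} against $\sM(dw)$. Each loop belongs to a bounded number of the sets $\fA(x,r_j)$. By Lemma~\ref{lem-local} and the Cauchy--Schwarz inequality,
\[
|\bE[FK_H]|^2\preceq\Big(\sum_Ir_j^{-4}\,\bE[X_I^2]\Big)\int(F(S)-\overline F(O))^2\,d\bW_n=\Big(\sum_Ir_j^{-4}\,\bE[X_I^2]\Big)\,\cE_n(F).
\]

For each $z\in B(x,r_j)$, all of the balls $B(w,55r_j)$ with $w\in B(x,r_j)$ are contained in $B_t=B(z,e^{-t})$ with $t=j-5$. So in the notation of Lemma~\ref{lem-cost},
\[
X_I^2\le\sM(B_t)^2\,y_t^{1/5}\,\one\{y_t\ge\tfrac12,\ \mu(B_*)\ge\delta_0\}.
\]
Averaging over $z\in B(x,r_j)$ produces a further factor of $r_j^{-2}$. Summing over $I$ then bounds $\sum_Ir_j^{-4}\bE[X_I^2]$ by a constant times the integral over $z$ of the sum in Lemma~\ref{lem-cost}. This is $\preceq n^{\theta_+}$.
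\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The upper bound follows from \eqref{eq-spectral} and Proposition~\ref{prop-upper}.

For the lower bound, choose $H$ as in Lemma~\ref{lem-nonzero} and put $c_1=|\bE[\Phi K_H]|>0$. By Proposition~\ref{prop-flow} and \eqref{eq-spectral},
\[
\big|\bE[(P^n_t\Phi)K_H]\big|^2\preceq n^{\theta_+}/t .
\]
So there is a constant $T$, independent of $n$, such that at $t_*=Tn^{\theta_+}$ we have $|\bE[(\Phi-P_{t_*}^n\Phi)K_H]|\ge c_1/2$.

The function $\Phi-P^n_{t_*}\Phi$ is uniformly bounded, and $K_H$ is a fixed integrable random variable. Hence $\|\Phi-P^n_{t_*}\Phi\|_2\ge c_2$ for a constant $c_2>0$ which does not depend on $n$. By the spectral theorem, the function $t\mapsto\bE[\Phi(\Phi-P_t^n\Phi)]$ is concave, non-decreasing and zero at $0$, and its value at $t_*$ is at least $c_2^2$. It is therefore at least $c_2^2\min\{1,t/t_*\}$. Now apply \eqref{eq-spectral}.
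\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-metric}]
Suppose that $t_n=o(n^{\theta_-})$. By Theorem~\ref{thm-main}, Lemma~\ref{lem-dense} and stationarity, $F(S^n_{t_n})-F(S^n_0)\to0$ in $L^2$ for every $F\in L^2$. Partition $X$ into countably many Borel sets of small diameter, and apply this to the indicators of their preimages under $\Theta$. This proves the first assertion.

For the second, write a cross-ratio observable as $\Phi(S)=\wt\Phi(\Theta(S))$ with $\wt\Phi$ bounded and measurable. Approximate $\wt\Phi$ in $L^2$ by bounded Lipschitz functions and use stationarity. If $\Delta_n\to0$ in probability, we find that $\Phi(S^n_{t_n})-\Phi(S^n_0)\to0$ in $L^2$. The lower bound in Theorem~\ref{thm-main} then forces $t_n=o(n^{\theta_+})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-brownian}]
For $\gamma=\sqrt{8/3}$ we have $\theta_-=\theta_+=1/2$. The quantum sphere determines its metric measure space, which is the Brownian sphere \cite{MS1,MS2}. Conversely, the metric measure space determines the quantum sphere up to reflection \cite{MS3}. So both parts of Corollary~\ref{cor-metric} apply to the Gromov--Hausdorff--Prokhorov distance.
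\end{proof}

\appendix

\section{Loops are rarely thin}

The two estimates in this appendix are used only in the proof of Lemma~\ref{lem-loops}. The \emph{hull} of a loop is its union with the bounded components of its complement.

\begin{lem}
\label{lem-hull}
Let $\xi$ be a Brownian loop of duration one. There is a random variable $\Lambda\ge1$ with all moments finite such that the following hold. The diameter of $\xi$ is at most $\Lambda$. For every $x\in\xi$ and $r\in(0,1]$, the hull of $\xi$ contains a disk of radius $r^{3/2}/\Lambda$ which lies in $B(x,r)$.
\end{lem}
\begin{proof}
The diameter has a Gaussian tail. Let $y$ be large and let $r\le1$ be dyadic. Divide each half of $[0,1]$ into intervals of length comparable to $r^{5/2}/y$. On each half, the increments of $\xi$ have a bounded density with respect to those of a Brownian motion.

For a Brownian motion, the path on one of these intervals has diameter more than $r/4$ with probability $\preceq\exp(-cyr^{-1/2})$. The interval contains order $yr^{-1/2}$ disjoint subintervals of length $r^3/y^2$. On each of these, independently and with probability bounded below, the path surrounds a disk of radius $r^{3/2}/y$. So the probability that no such disk is surrounded is also $\preceq\exp(-cyr^{-1/2})$.

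A union bound over the intervals and over $r$ gives a failure probability which decays faster than any power of $y$. Off the failure event, the second assertion holds with $\Lambda$ equal to a constant times $y$.
\end{proof}

\begin{lem}
\label{lem-macro}
Fix $c,L>0$. Consider the loops both of whose sides have spherical diameter at least $c$, and for which the smaller of the two spherical inradii lies in $[\rho,2\rho]$. Their $\fw$-mass is $\preceq\rho^L$.
\end{lem}
\begin{proof}
The measure $\fw$ is invariant under rotations of the sphere. At the cost of a factor $\preceq\rho^{-2}$, we may therefore assume that the spherical ball of radius $\rho/2$ around $\infty$ lies in the side with the larger inradius. Then $\eta\subset B(0,C/\rho)$, the loop $\eta$ meets $B(0,C)$, and its Euclidean diameter is at least $1/C$, where $C$ depends only on $c$. Its bounded side has spherical inradius at most $2\rho$.

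Write $\eta$ as the outer boundary of $x+\sqrt T\xi$. By Lemma~\ref{lem-hull}, $\Lambda^{-1}\preceq\sqrt T\preceq\Lambda/\rho$. Apply that lemma at a point of $\eta\cap B(0,C)$ with $r=\min\{1,T^{-1/2}\}$. It shows that the bounded side has spherical inradius at least a constant times
\[
\min\{T^{1/2},T^{-1/4}\}/\Lambda\succeq\rho^{1/2}\Lambda^{-2}.
\]
Hence $\Lambda\succeq\rho^{-1/4}$. Integrating $dx\,T^{-2}dT$ over $|x|\le C/\rho$ and $T\succeq\Lambda^{-2}$, we find that the mass in question is at most a constant times $\rho^{-4}\,\E[\Lambda^2;\Lambda\succeq\rho^{-1/4}]$. This decays faster than any power of $\rho$.
\end{proof}

\end{document}
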